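\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\ba}{\mathbf{a}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\conf}[1]{\langle #1\rangle}

\title{From one face to many: bijections for the KP and Toda equations of maps in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chapuy's trisection bijection builds one-face maps from one-face maps of smaller
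genus carrying an odd number of marked vertices. We extend the resulting identity,
with a bijective proof, to maps of any genus with any number of faces of
prescribed degrees.

The construction explores a map edge by edge, records a walk, and cuts this walk
at its successive minima. It gives a direct bijection for an infinite family of
Hirota equations, including the KP equation, and a bijective proof of the Toda
equation. We deduce bijective proofs, in every genus and for every number of faces,
of the recurrences of Goulden--Jackson and Carrell--Chapuy, and of Louf's
recurrence for bipartite maps.

\medskip
{\small\noindent{\bf Keywords:} Maps on surfaces, Bijection, KP hierarchy, Toda equation.}
\end{abstract}

\section{Introduction.}

A \emph{map} is a connected graph drawn on a closed oriented surface, which it cuts
into disks called \emph{faces}. Let $\epsilon_g(n)$ be the number of rooted
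one-face maps of genus $g$ with $n$ edges. Chapuy~\cite{Ch} found $2g$ special
corners in each of these maps, the trisections. He showed that marking one of them
amounts to choosing a one-face map of smaller genus with an odd number of marked
vertices. With $v=n+1-2g$, this reads
\begin{equation}\label{eq:chapuy}
2g\,\epsilon_g(n)=\sum_{\kappa\ge1}\binom{v+2\kappa}{2\kappa+1}\epsilon_{g-\kappa}(n).
\end{equation}
Chapuy, F\'eray and Fusy~\cite{CFF} turned this into a correspondence between
decorated trees and $2^{n+1}$ copies of the set of one-face maps, and deduced the
Harer--Zagier recurrence.

For maps with many faces, the simplest known recurrences come from integrable
hierarchies. Let $\theta_n(x)$ count rooted triangulations with $2n$ faces by
vertices, and let $q_n(x,y)$ count rooted maps with $n$ edges by vertices and
faces. All genera are included, and Euler's formula recovers the genus from the
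exponents. Set $\theta_0=x^2$, $q_0=xy$ and $\theta_{-1}=q_{-1}=0$. From the KP
equation, Goulden and Jackson~\cite{GJ} and Carrell and Chapuy~\cite{CC} obtained,
for $n\geq1$,
\begin{align}
(n+1)\theta_n={}&4n(3n-2)(3n-4)\theta_{n-2}+4(3n-1)x\,\theta_{n-1}\notag\\
&+4\sum_{i+j=n-2}(3i+2)(3j+2)\theta_i\theta_j+2x\,\mathbf{1}_{n=1},\label{eq:GJ}\\
(n+1)q_n={}&(2n-1)(n-1)(2n-3)q_{n-2}+2(2n-1)(x+y)q_{n-1}\notag\\
&+3\sum_{i+j=n-2}(2i+1)(2j+1)q_iq_j.\label{eq:CC}
\end{align}
Louf~\cite{L2} derived from the Toda hierarchy a recurrence for bipartite maps with
prescribed face degrees (Equation~\eqref{eq:louf} below).

As far as we know, bijective proofs of these formulas were confined to extreme
cases. The one-face case is in~\cite{CFF}. Louf~\cite{L1} treated the planar case
of~\eqref{eq:GJ} and~\eqref{eq:CC}, and sketched a proof for two-faced precubic
maps of any genus. Schabanel~\cite{Sch} treated the planar case
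of~\eqref{eq:louf}. Both~\cite{L1} and~\cite{Sch} present the general case as an
open problem.

In this paper we remove the restrictions on the genus and on the number of faces.
Call a map \emph{planted} if it has a distinguished face of degree $1$, and
\emph{doubly planted} if it has an ordered pair of such faces. The other faces are
\emph{inner}. Let $P_g(\ff)$ and $R_g(\ff)$ count planted and doubly planted maps
of genus $g$ with $f_i$ inner faces of degree $i$, where $\ff=(f_1,f_2,\dots)$, and
let $f=\sum_if_i$. Our main result (Theorem~\ref{thm:main}) relates planted maps
with a marked edge to pairs made of a planted map with an odd number of marked
vertices and a doubly planted map. It gives
\begin{equation}\label{eq:identity}
(2g+f-1)P_g(\ff)=\sum_{\kappa\ge1}\binom{v+2\kappa}{2\kappa+1}P_{g-\kappa}(\ff)
+\sum_{\substack{\ff'+\ff''=\ff,\ \ff''\neq\mathbf 0\\ g'+g''+\kappa=g}}
\binom{v'}{2\kappa+1}P_{g'}(\ff')R_{g''}(\ff''),
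\end{equation}
where $v$ and $v'$ are the numbers of vertices of the maps counted by $P_g(\ff)$
and $P_{g'}(\ff')$. For $f=1$ the second sum vanishes and we
find~\eqref{eq:chapuy}.

On the way we construct a bijection for one Hirota equation of the KP hierarchy in
each weight (Theorem~\ref{thm:KP}), and one for the Toda equation
(Theorem~\ref{thm:toda}). All of them keep track of the degree of every face. The
recurrences~\eqref{eq:GJ}, \eqref{eq:CC} and~\eqref{eq:louf} then follow from local
operations on edges.

\medskip
\noindent{\bf Scope of the results.} As identities between numbers, the KP and Toda
equations for maps are known~\cite{AvM,GJ,L2}, and~\eqref{eq:identity} is also a
consequence of the Toda hierarchy. What is new is the bijections, which use no
integrability. That of Theorem~\ref{thm:KP} is direct and runs in polynomial time.
Those of Theorems~\ref{thm:toda} and~\ref{thm:main} act on $2^e$ and $2^{e+2}$
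copies of each side, where $e$ is the number of edges; as in~\cite{CFF}, the copies
can be removed by a matching argument. These two bijections contain an iterative
step, for which we give no worst-case bound. For one face we recover Chapuy's
identity but not his bijection, which is simpler and only identifies vertices.

\medskip
\noindent{\bf Related ideas.} Root-edge deletion is due to Tutte, and in higher
genus to Walsh and Lehman~\cite{WL}. In the planar case, Budd~\cite{B1,B2} viewed
its iteration as a random walk and used the ladder decomposition of that walk.
Borot, Giacchetto and Merkens~\cite{BGM} iterate it in any genus, until the topology
changes, to explain the topological recursion. Our exploration continues through
the changes of topology. Running a walk from a different height is a relative of
the sliding operations of~\cite{Bet,L1,Sch}. The signs carried by our objects are
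the combinatorial form of Hirota's doubling $\tau\cdot\tau$~\cite{MJD}.

\section{Configurations and their exploration.}\label{sec:explo}

\subsection{Maps with active and passive boundaries.}

In the next definition maps may be disconnected or empty. They are obtained by
gluing in pairs the sides of finitely many oriented polygons, so as to form a closed
oriented surface. A polygon without sides is allowed, and stands for an isolated
vertex. Everything is considered up to isomorphism.

\begin{definition}\label{def:conf}
Let $\ba$ and $\bm$ be finite lists of nonnegative integers. A \emph{configuration}
of type $(\ba\mid\bm)$ is a map equipped with:
\begin{itemize}\setlength{\itemsep}{0pt}
\item an \emph{active boundary} for each entry of $\ba$ and a \emph{passive
boundary} for each entry of $\bm$. These are distinct faces whose degrees are the
given entries, and each one of positive degree has a distinguished \emph{root} side;
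\item a set of \emph{marked} vertices;
\item a sign $+$ or $-$ on each connected component.
\end{itemize}
We require that each component contain a boundary, and that in each component the
number of active boundaries plus the number of marked vertices be even (the
\emph{parity condition}). The faces that are not boundaries are \emph{inner}. The
\emph{weight} is the product of a factor $x$ per unmarked vertex and a factor $t_m$
per inner face of degree $m$.
\end{definition}

We write $\conf{\ba\mid\bm}^\bullet$ for the set of these configurations, and
$\conf{\ba\mid\bm}$ for the subset of those without marked vertices. The notation
$\conf{\ba\mid\bm}^\circ$ stands for either of the two, the same choice being made
throughout a formula. The type and the weight determine the number of edges, so
there are finitely many configurations of given type and weight. The order of the
entries of $\ba$ is immaterial.

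A \emph{family} $\cA$ is a collection of weighted sets $\cA(\bm)$ indexed by lists.
For instance $\conf{\ba}^\circ$ denotes the family
$\bm\mapsto\conf{\ba\mid\bm}^\circ$. Sums are disjoint unions and $k\cA$ means $k$
copies of $\cA$. We write $\cA\simeq\cB$ when we have constructed a
weight-preserving bijection $\cA(\bm)\to\cB(\bm)$ for every $\bm$.

An active boundary of degree $0$ is an isolated vertex, which has to be marked.
Erasing it and remembering its sign gives
\begin{equation}\label{eq:zero}
\conf{0,\ba}=\varnothing,\qquad \conf{0,\ba}^\bullet\simeq 2\conf{\ba}^\bullet .
\end{equation}

\subsection{Deleting a root edge.}

Consider a boundary with sides $s_1,\dots,s_k$, where $k\ge1$ and $s_1$ is the root.
Deleting the edge that carries $s_1$ has one of two effects.

\smallskip
\noindent{\bf Merge.} If $s_1$ is glued to the side $r_1$ of another face
$r_1\dots r_m$, the two faces become one boundary $s_2\dots s_kr_2\dots r_m$ of
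degree $k+m-2$.

\smallskip
\noindent{\bf Split.} If $s_1$ is glued to $s_{i+2}$, we get a \emph{left} boundary
$s_2\dots s_{i+1}$ and a \emph{right} boundary $s_{i+3}\dots s_k$, of degrees $i$
and $j=k-2-i$.

\smallskip
New boundaries are rooted at the first side listed. The vertices and their marks do
not change. A merge preserves the components. A split either preserves them, or is
\emph{separating}: it cuts one component into two pieces, each containing one of the
new boundaries.

Both operations can be undone. For a split, it is enough to know which boundary is
the left one. For a merge, we need $k$ and $m$ and, if the other face was a boundary,
the position of its root among its $m$ sides.

\subsection{Walks, and the exploration of a boundary.}

\begin{definition}
A \emph{step} from a list $\bm$ is one of the following.
\begin{itemize}\setlength{\itemsep}{0pt}
\item An \emph{inner step}: choose $m\ge1$ and leave the list unchanged. The
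increment is $m-2$.
\item An \emph{absorption}: choose a positive entry $m$ of the list and an element of
$\{1,\dots,m\}$, and delete this entry. The increment is $m-2$.
\item An \emph{emission}: choose $i\ge0$ and append it to the list. The increment is
$-i-2$.
\end{itemize}
An inner step has weight $t_m$, and the others have weight $1$. A \emph{walk} is a
finite sequence of steps, each starting from the list produced by the previous one.
Its weight is the product of the weights of its steps.
\end{definition}

The essential point is that a walk has increments but no prescribed height, so it can
be run from any starting height.

For a set of walks $W$ and a family $\cA$, let $(W\cA)(\bm)$ be the set of pairs made
of a walk of $W$ from $\bm$ to some list $\bm'$ and an element of $\cA(\bm')$.
Weights multiply. We write $WW'\cA$ for $W(W'\cA)$; the order of the factors
matters. Clearly $\cA\simeq\cB$ implies $W\cA\simeq W\cB$.

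Let $S_d$ be the set of steps of increment $d$, and let $\ba\setminus a_p$ be the
list $\ba$ without its $p$-th entry.

\begin{lemma}\label{lem:step}
For $k\ge1$,
\[
\conf{k,\ba}^\circ\simeq\sum_{k'\ge0}S_{k'-k}\conf{k',\ba}^\circ
+\sum_p a_p\,S_{-a_p-k}\conf{\ba\setminus a_p}^\circ .
\]
\end{lemma}

\begin{proof}
Delete the root edge of the first active boundary.

If it merges with an inner face or a passive boundary, declare the result active.
The information needed to go back is exactly an inner step or an absorption, and
every step of these two kinds leads to some $k'\geq0$.

If it merges with the active boundary of degree $a_p\geq1$, declare the result
passive and append it to the list. The parity condition is preserved. There are $a_p$
positions for the lost root, and the emission of $k+a_p-2$ is the only step of
increment $-a_p-k$. This gives the second sum.

It remains to match the splits with the emissions leading to some $k'\ge0$. One new
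boundary will be active, of degree $k'$. The other will be passive, of degree
$k-2-k'$, and is appended to the list. We choose as follows.
\begin{itemize}\setlength{\itemsep}{0pt}
\item If the split is not separating, the left boundary is active and the sign is kept.
\item If it is separating, the parity condition holds for exactly one of the two
choices, and we make that choice. The piece with the new active boundary keeps the old
sign. The other piece gets the sign $-$ if it is the left one, and $+$ otherwise.
\end{itemize}
Conversely, take any configuration whose first active boundary and last passive
boundary have degrees $k'$ and $k-2-k'$. If they lie in the same component, the active
one was on the left. If not, the sign of the passive one's component tells its side,
and the sign of the active one's component is the old sign. In both cases there is
exactly one way to restore the edge, and the result satisfies the parity condition.
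\end{proof}

For $a\ge1$ and $b\ge0$, let $T_{a,b}$ be the set of walks which, run from height $a$,
end at height $-b$ and are at positive height at all earlier times. Let $T_{0,0}$
consist of the empty walk, and let $T_{0,b}=\varnothing$ for $b\ge1$.

\begin{proposition}[Exploration]\label{prop:explo}
For $a\ge0$,
\begin{align}
\conf{a,\ba}&\simeq\sum_p a_p\,T_{a,a_p}\conf{\ba\setminus a_p},\label{eq:explo}\\
\conf{a,\ba}^\bullet&\simeq 2\,T_{a,0}\conf{\ba}^\bullet
+\sum_p a_p\,T_{a,a_p}\conf{\ba\setminus a_p}^\bullet.\label{eq:explomarked}
\end{align}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:step} repeatedly to the first active boundary, recording the
steps. Each application removes an edge. So either this boundary eventually merges
with another active one, and the walk ends at height $-a_p$, or its degree reaches $0$,
and we use~\eqref{eq:zero}. Every application is reversible.
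\end{proof}

We call this \emph{exploring} from the boundary of degree $a$, and we call the inverse
operation \emph{rebuilding}. A passive boundary emitted by the walk may be absorbed
later on, or may stay connected to other ones. This is where the handles of the surface
are stored, and it does not depend on the height.

\section{Cutting the walk at its minima.}\label{sec:ladder}

\subsection{Ladder pieces.}

For $p\ge1$ let $L_p=T_{1,p-1}$. Its elements, the \emph{pieces of size $p$}, are the
walks that go below their starting height only at their last step, and end $p$ units
below it. Let $C_q=T_{q,0}$ for $q\ge0$, and $C_q=\varnothing$ for $q<0$.

Cut a walk of $T_{a,b}$ each time it reaches a new strict minimum. For $a\geq1$, this
identifies $T_{a,b}$ with the sequences of pieces whose sizes add up to $a+b$ and whose
last size is larger than $b$. In particular $C_q$ is the set of all sequences of pieces
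of total size $q$, and
\begin{equation}\label{eq:ladder}
T_{a,b}\simeq\sum_{p>b}C_{a+b-p}L_p\qquad(a\ge0,\ b\ge1).
\end{equation}

Let $\cV=\conf{\,}$ be the family with no active boundary and no marked vertex, and let
$\cK_n=\conf{n-1,1}$ for $n\ge2$. An element of $\cK_n$ can be explored from either
active boundary. Starting from the one of degree $1$ gives
\begin{equation}\label{eq:K1}
\cK_n\simeq(n-1)L_n\cV .
\end{equation}
Starting from the one of degree $n-1$ gives
\begin{equation}\label{eq:K2}
\cK_n\simeq T_{n-1,1}\cV\simeq\sum_{p\ge2}C_{n-p}L_p\cV .
\end{equation}
If in~\eqref{eq:K2} we set the first piece aside and rebuild the others, we get
\begin{equation}\label{eq:K3}
\cK_n\simeq L_n\cV+\sum_{p=1}^{n-2}L_p\cK_{n-p}.
\end{equation}

\subsection{A first example: a digon and a monogon.}

For $n=3$ these bijections read $2L_3\cV\simeq\cK_3\simeq L_3\cV+L_1\cK_2$. To see what
they do, explore from the digon until the monogon is reached.

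If the walk never visits height $1$, it can be rebuilt from height $1$ instead of $2$.
The digon then becomes a monogon and the monogon becomes a digon: one unit of length has
slid across the map.

If the walk does visit height $1$, it falls into two pieces. The second one joins two
monogons. The first one goes from height $1$ to height $0$, which
by~\eqref{eq:explomarked} is what one sees when exploring towards a marked vertex. This
is the origin of the marked vertices in~\eqref{eq:identity}.

\subsection{The KP bijection.}

In this subsection, sums over $a,b$ are restricted to $a,b\ge1$.

\begin{lemma}\label{lem:unit}
For $n\ge2$,
\[
n\cK_n\simeq 2\sum_{a+b=n}T_{a,b}\cV+\sum_{a+b\le n-2}T_{a,b}\cK_{n-a-b}.
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:K2}, an element of $\cK_n$ is a sequence of pieces of sizes
$p_1,\dots,p_r$, with sum $n$ and $p_r\ge2$, followed by an element of $\cV$. We encode
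the choice of one of the $n$ copies by a pair $(s,b)$ with $1\le s\le r$ and
$0\le b<p_s$.

Suppose that $b\ge1$, and put $a=p_1+\dots+p_s-b$. The first $s$ pieces form an arbitrary
walk of $T_{a,b}$. If $s=r$, we obtain $\sum_{a+b=n}T_{a,b}\cV$. If $s<r$, we rebuild the
remaining pieces into an element of $\cK_{n-a-b}$ and obtain the second sum.

Suppose that $b=0$, and put $p=p_s+\dots+p_r\geq2$. The first $s-1$ pieces form an
arbitrary walk of $C_{n-p}$. Rebuild the others into an element of $\cK_p$, and explore it
again from its other active boundary. By~\eqref{eq:K1} and~\eqref{eq:ladder}, this case
contributes
\[
\sum_{p\ge2}C_{n-p}\cK_p\simeq\sum_{p\ge2}(p-1)C_{n-p}L_p\cV
\simeq\sum_{b\ge1}\sum_{p>b}C_{n-p}L_p\cV\simeq\sum_{a+b=n}T_{a,b}\cV .\qedhere
\]
\end{proof}

For a permutation $\sigma\in\mathfrak S_n$, let $\conf{\sigma}$ be the family $\conf{\ba}$,
where $\ba$ lists the lengths of the cycles of $\sigma$, ordered by their smallest
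elements.

\begin{theorem}[The KP bijection]\label{thm:KP}
For every $n\ge2$ there is an explicit bijection, preserving the number of vertices and
the degrees of the inner faces and passive boundaries,
\[
n!\,\conf{n-1,1}\ \simeq\ 2\sum_{\sigma\in\mathfrak S_n}\conf{\sigma}.
\]
\end{theorem}

\begin{proof}
Let $\cH_n=\sum_{\sigma\in\mathfrak S_n}\conf{\sigma}$, so that $\cH_0=\cV$ and
$\cH_1=\varnothing$. For $n\geq2$, explore from the boundary attached to the cycle
containing $1$, of length $a$. By~\eqref{eq:explo}, the exploration ends on the boundary
attached to another cycle, of length $b$, with one of $b$ positions. We read this position
as an element of that cycle.

Write the first cycle starting from $1$, then the second one starting from this element.
The result is an arbitrary word of $a+b$ distinct letters beginning with $1$. Relabelling
the other letters in increasing order, we get
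\[
\cH_n\simeq\sum_{a+b\le n}\frac{(n-1)!}{(n-a-b)!}\,T_{a,b}\cH_{n-a-b}.
\]
By induction $2\cH_m\simeq m!\,\cK_m$ for $2\le m<n$. Hence
\[
2\cH_n\simeq(n-1)!\Big(2\sum_{a+b=n}T_{a,b}\cV+\sum_{a+b\le n-2}T_{a,b}\cK_{n-a-b}\Big),
\]
and Lemma~\ref{lem:unit} identifies the right-hand side with $n!\,\cK_n$.
\end{proof}

The bijection consists of $O(n)$ explorations and rebuildings, so it can be computed in
polynomial time.

\section{Trading two monogons for marked vertices.}\label{sec:toda}

\subsection{Iterating the slide.}

We use the simplest form of the involution principle of Garsia and Milne~\cite{GM}. Let
$\varphi:\cA+\cZ\to\cB+\cZ$ be a bijection between finite sets. Starting from an element of
$\cA$, apply $\varphi$ until the result is no longer in $\cZ$. This defines a bijection
$\cA\to\cB$, whose inverse is obtained in the same way from $\varphi^{-1}$. We call this
\emph{cancelling} $\cZ$.

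\begin{lemma}\label{lem:slide}
For $n\ge2$,
\[
2L_n\cV+\sum_{p=2}^{n-2}L_p\cK_{n-p}\simeq2\,C_{n-2}\cK_2 .
\]
\end{lemma}

\begin{proof}
For $n=2$ this is~\eqref{eq:K1}. Let $n\ge3$. Call the two sides $\cA$ and $\cB$, and let
$\cZ=\conf{n-2,2}$. Exploring $\cZ$ from each of its active boundaries, and
using~\eqref{eq:ladder}, gives
\[
\cZ\simeq2\sum_{p\ge3}C_{n-p}L_p\cV
\qquad\text{and}\qquad
\cZ\simeq(n-2)\big(L_n\cV+L_1L_{n-1}\cV\big).
\]
Apply~\eqref{eq:K2} to two copies of $\cK_n$. The terms with $p\ge3$ form $\cZ$, and those
with $p=2$ form $\cB$. Thus $2\cK_n\simeq\cB+\cZ$.

Now apply~\eqref{eq:K1} to the first copy and~\eqref{eq:K3} to the second. In the term
$p=1$ of~\eqref{eq:K3}, apply~\eqref{eq:K1} to $\cK_{n-1}$. This gives
\[
2\cK_n\simeq nL_n\cV+(n-2)L_1L_{n-1}\cV+\sum_{p=2}^{n-2}L_p\cK_{n-p}\simeq\cA+\cZ .
\]
For a fixed list and weight all these sets are finite, and we cancel $\cZ$.
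\end{proof}

\begin{remark}
The trajectories followed during the cancellation are disjoint. For a fixed list and weight
we also have $|\cZ|\le2|\cK_n|\le(n-1)|\cA|$. So the average number of iterations is at most
$n$, whatever the size of the maps.
\end{remark}

\begin{lemma}\label{lem:square}
For $k\ge2$,
\[
2\cK_k+\sum_{i+j=k-2}T_{i,1}\conf{j,1}\simeq2\sum_{i+j=k-2}C_iC_j\cK_2 .
\]
\end{lemma}

\begin{proof}
Expand $\cK_k$ by~\eqref{eq:K2}. In the sum on the left only $j\ge1$ contributes. There we
write $T_{i,1}\simeq\sum_{p\ge2}C_{i+1-p}L_p$ and put $n=p+j+1$. The left-hand side becomes
\[
\sum_{n=2}^{k}C_{k-n}\Big(2L_n\cV+\sum_{p=2}^{n-2}L_p\cK_{n-p}\Big),
\]
and we apply Lemma~\ref{lem:slide} inside the parentheses.
\end{proof}

\subsection{The Toda bijection.}

We now delete the root edge of a passive boundary. For a family $\cA$ and $k\ge1$, put
\[
\Omega\cA(\bm,k)=2\sum_s\{s\}\times\cA(\bm_s,k+d_s)+\sum_{i+j=k-2}\cA(\bm,i,j).
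\]
Here $s$ runs over the inner steps and absorptions from $\bm$, with resulting list $\bm_s$
and increment $d_s$.

\begin{lemma}\label{lem:passive}
For $k\ge1$,
\[
2\conf{\ba\mid\bm,k}^\circ\simeq\Omega\conf{\ba}^\circ(\bm,k)
+2\sum_pa_p\conf{a_p+k-2,\ba\setminus a_p\mid\bm}^\circ
+\sum_{i+j=k-2}\conf{i,j,\ba\mid\bm}^\circ .
\]
\end{lemma}

\begin{proof}
View the factor $2$ on the left as a coin, and delete the root edge of the last passive
boundary. After a merge, the new boundary is active if the other face was active, and passive
otherwise. The coin is kept. This accounts for the terms with a factor $2$.

After a split into degrees $i$ (left) and $j$ (right), the two new boundaries are declared
both passive or both active. If the split is not separating, both choices are allowed and the
coin decides. If it is separating, the parity condition decides; the left piece keeps the old
sign and the coin gives the sign of the right piece. Each element of
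$\conf{\ba\mid\bm,i,j}^\circ+\conf{i,j,\ba\mid\bm}^\circ$ is obtained exactly once.
\end{proof}

Let $\cD=\conf{1,1\mid\varnothing}$ be the set of signed doubly planted maps, and define the
family $\cM$ by $\cM(\bm)=\conf{\varnothing\mid\bm}^\bullet\times\cD$. For a given list and
weight, the elements of $\cK_2(\bm)$ and of $\cM(\bm)$ have the same total number of edges.

\begin{theorem}[The Toda bijection]\label{thm:toda}
Fix a list $\bm$ and a weight, and let $e$ be the corresponding number of edges. For objects
of this weight there is an explicit bijection
\[
2^e\,\conf{1,1\mid\bm}\ \simeq\ 2^e\,\conf{\varnothing\mid\bm}^\bullet\times\cD .
\]
\end{theorem}

\begin{proof}
We use induction on $e$, and then on the length of the list. For the empty list both sides are
$2^e\cD$. If the last entry is $0$, it is on both sides an isolated unmarked vertex with a sign,
which we set aside.

Otherwise write the list as $(\bm,k)$ with $k\ge1$. We show that $\cK_2$ and $\cM$ decompose in
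the same way. All sums below are over $i+j=k-2$. By Lemma~\ref{lem:passive},
\[
2\cK_2(\bm,k)\simeq\Omega\cK_2(\bm,k)+4\conf{k-1,1\mid\bm}+\sum\conf{i,j,1,1\mid\bm}.
\]
If $k=1$, the last two terms are empty. If $k\geq2$, then~\eqref{eq:explo} gives
\[
\conf{i,j,1,1}\simeq jT_{i,j}\cK_2+2T_{i,1}\conf{j,1},
\]
and we apply two copies of Lemma~\ref{lem:square}. In both cases
\begin{equation}\label{eq:recK}
2\cK_2(\bm,k)\simeq\Omega\cK_2(\bm,k)+\sum\big((jT_{i,j}+4C_iC_j)\cK_2\big)(\bm).
\end{equation}

On the other side, apply Lemma~\ref{lem:passive} to the first factor of $\cM$. Two uses
of~\eqref{eq:explomarked} give $\conf{i,j}^\bullet\simeq(jT_{i,j}+4C_iC_j)\conf{\,}^\bullet$.
Therefore
\begin{equation}\label{eq:recM}
2\cM(\bm,k)\simeq\Omega\cM(\bm,k)+\sum\big((jT_{i,j}+4C_iC_j)\cM\big)(\bm).
\end{equation}

The elements of $\cM$ on the right of~\eqref{eq:recM} have at most $e-1$ edges, since an edge has
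been deleted. The same then holds for the elements of $\cK_2$ on the right of~\eqref{eq:recK},
which occur with the same lists and weights. Take $2^{e-1}$ copies of both decompositions. The
induction hypothesis matches their right-hand sides term by term.
\end{proof}

\subsection{The main theorem.}

Fix $g$ and $\ff$. A planted map of genus $g$ with inner faces $\ff$ has
$e=\frac12(1+\sum_iif_i)$ edges, counting the loop around the monogon, and $v=e-f+1-2g$ vertices.

Let $\cA_g(\ff)$ be the set of these maps with a marked edge. Let $\cB_g(\ff)$ be the set of pairs
made of
\begin{itemize}\setlength{\itemsep}{0pt}
\item a planted map of genus $g'$ with inner faces $\ff'$ and $2\kappa+1$ marked vertices,
\item a doubly planted map of genus $g''$ with inner faces $\ff''$,
\end{itemize}
where $\kappa\geq0$, $\ff'+\ff''=\ff$ and $g'+g''+\kappa=g$.

\begin{theorem}[Main theorem]\label{thm:main}
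For every genus $g$ and every $\ff$, there is an explicit bijection
\[
2^{e+2}\cA_g(\ff)\longrightarrow2^{e+2}\cB_g(\ff).
\]
\end{theorem}

\begin{proof}
We work with objects of weight $x^v\prod_it_i^{f_i}$. An element of $\conf{2,1\mid\varnothing}$ is
connected, by the parity condition. Collapsing its digon gives a signed planted map with a marked
oriented edge. We distinguish the two orientations of an edge by any fixed traversal from the
monogon. Thus $4\cA_g(\ff)\simeq\cK_3(\varnothing)$. By~\eqref{eq:K1} and Lemma~\ref{lem:slide} with
$n=3$,
\[
4\cA_g(\ff)\simeq(2L_3\cV)(\varnothing)\simeq(2C_1\cK_2)(\varnothing).
\]

An element of $\conf{1\mid\varnothing}^\bullet$ is a signed planted map with an odd number
$2\kappa+1$ of marked vertices. Pair it with an element of $\cD$, so that the total weight is the
prescribed one. The two maps have $e+1$ edges, $f+3$ faces and $v+2\kappa+1$ vertices in total. By
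Euler's formula, the condition on the number of vertices is equivalent to $g'+g''+\kappa=g$. Hence,
by~\eqref{eq:explomarked},
\[
4\cB_g(\ff)\simeq\conf{1\mid\varnothing}^\bullet\times\cD\simeq(2C_1\cM)(\varnothing).
\]

A walk of $C_1$ is not empty, so the elements of $\cM$ and $\cK_2$ that occur here have at most $e$
edges. After taking $2^e$ copies, Theorem~\ref{thm:toda} matches the two decompositions.
\end{proof}

\begin{remark}
The copies can be removed. A bijection $2\cA\to2\cB$ between finite sets defines a $2$-regular
bipartite multigraph on $\cA+\cB$. In each cycle, keep every other edge, starting with the one given
by the first copy of the smallest element of $\cA$ (for a fixed total order). This is a bijection
$\cA\to\cB$. Repeating the operation gives a bijection $\cA_g(\ff)\to\cB_g(\ff)$. We make no claim
about the efficiency of this last step.
\end{remark}

\section{Enumerative corollaries.}\label{sec:enum}

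\subsection{The identity for all maps.}

\begin{corollary}
Identity~\eqref{eq:identity} holds for all $g$ and $\ff$. It determines all the numbers $P_g(\ff)$
from the numbers of plane trees.
\end{corollary}

\begin{proof}
We have $|\cA_g(\ff)|=eP_g(\ff)$. The only doubly planted map without inner faces is a single loop on
the sphere. So the pairs of $\cB_g(\ff)$ with $\ff''=\mathbf 0$ are counted by $vP_g(\ff)$ for
$\kappa=0$, and by the first sum of~\eqref{eq:identity} for $\kappa\ge1$. The other pairs are counted
by the second sum. Since $e-v=2g+f-1$, the identity follows.

For $\ff''\ne\mathbf0$, deleting the second loop of a doubly planted map leaves a planted map with a
marked corner in an inner face. The genus and the number of inner faces are unchanged. Moreover
$P_{g'}(\mathbf 0)=0$. So the right-hand side of~\eqref{eq:identity} only involves planted maps with a
smaller value of $2g+f$. The coefficient on the left vanishes only for $g=0$ and $f=1$, the case of
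plane trees.
\end{proof}

A planted map with a single inner face of degree $2n+1$ is a rooted one-face map with $n$ edges, with
a loop added at the root. So the case $f=1$ is~\eqref{eq:chapuy}. As an example with several faces,
take five triangles and $g=1$. The identity reads $6\cdot28=128+(4+16+20)$.

\subsection{The KP and Toda equations.}

Let $F_{\ba}$ be the series of connected maps with rooted boundaries of degrees $\ba$, without signs or
marks. The series of $\conf{\ba\mid\varnothing}$ is the sum, over the partitions of the entries of $\ba$
into blocks $B$ of even size, of $\prod_B2F_B$.

In the usual notation~\cite{MJD} this is $\tau^{-2}D_{a_1}\cdots D_{a_r}\tau\cdot\tau$. Here $\log\tau$ is
the series of connected maps weighted by $1/|\mathrm{Aut}|$, and $D_a$ is the Hirota derivative attached
to $a\,\partial/\partial t_a$. Let $D_\sigma$ be the product of the $D_a$ over the cycle lengths $a$ of
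$\sigma$. Theorem~\ref{thm:KP} is then a bijective form of the Hirota equations
\[
\Big(\frac1{n!}\sum_{\sigma\in\mathfrak S_n}D_\sigma-\frac12D_1D_{n-1}\Big)\tau\cdot\tau=0\qquad(n\ge2).
\]
For $n=4$ it says that $24\conf{3,1}\simeq16\conf{3,1}+6\conf{2,2}+2\conf{1,1,1,1}$. In terms of connected
maps, this is the KP equation
\begin{equation}\label{eq:KP}
4F_{3,1}=3F_{2,2}+F_{1,1,1,1}+6F_{1,1}^2 .
\end{equation}

Let $F_m^{\rm ev}$ count the maps of $F_m$ with a positive even number of marked vertices, the marked
vertices having weight $1$. Theorem~\ref{thm:toda} for the list $(m)$ gives
$2F_{1,1,m}+4F_{1,1}F_m=4F_{1,1}(F_m+F_m^{\rm ev})$, that is,
\begin{equation}\label{eq:toda}
F_{1,1,m}=2F_{1,1}F_m^{\rm ev}.
\end{equation}
Since $2F^{\rm ev}_m(x)=F_m(x+1)+F_m(x-1)-2F_m(x)$, these are the logarithmic derivatives of the Toda
equation $F_{1,1}=x\,\tau(x+1)\tau(x-1)/\tau(x)^2$.

\subsection{Triangulations.}

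\begin{corollary}[\cite{GJ}]
The recurrence~\eqref{eq:GJ} holds.
\end{corollary}

\begin{proof}
Take $t_3=t$ and all other $t_m$ equal to $0$. Root-edge deletion gives
\[
F_2=x^2+tF_3,\quad F_1=tF_2,\quad F_{1,1}=x+tF_{2,1},\quad
F_{1,1,1}=tF_{2,1,1},\quad F_{1,1,1,1}=tF_{2,1,1,1}.
\]
The first relation shows that $F_2=\sum_{n\geq0}\theta_nt^{2n}$. An additional boundary of degree $2$ is a
marked oriented edge, and one of degree $3$ is a marked side of an inner triangle. Hence, with sums over
$n\geq0$,
\begin{gather*}
F_{3,1}=\sum(6n+3)\theta_nt^{2n},\qquad F_{2,2}=\sum(6n+2)\theta_nt^{2n},\qquad
F_{1,1}=x+\sum(6n+4)\theta_nt^{2n+2},\\
F_{1,1,1,1}=12xt^2+\sum(6n+12)(6n+8)(6n+4)\theta_nt^{2n+4}.
\end{gather*}
The coefficient of $t^{2n}$ in~\eqref{eq:KP} is six times~\eqref{eq:GJ}.
\end{proof}

Each relation used in this proof is a local bijection. Apart from these bijections and that of
Theorem~\ref{thm:KP}, we have only removed terms common to both sides and divided by a constant.

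\section{Variants.}

\subsection{Bipartite maps.}

We now consider maps whose vertices are properly coloured in black and white. Unmarked white and black
vertices have weights $x$ and $y$. All degrees are replaced by half-degrees, and root sides run from white
to black. After a deletion, a new boundary is rooted at the first listed side that runs from white to
black.

A merge now produces half-degree $k+m-1$, and a split produces half-degrees with $i+j=k-1$. Accordingly the
increments of the steps become $m-1$ and $-i-1$. If $i=0$ the left piece is a black vertex, and if $j=0$ the
right piece is a white vertex. We therefore amend Definition~\ref{def:conf} for isolated vertices:
\begin{itemize}\setlength{\itemsep}{0pt}
\item an unmarked isolated vertex has sign $-$ if it is black and $+$ if it is white;
\item a marked isolated vertex has an arbitrary sign and no colour.
\end{itemize}

\begin{proposition}\label{prop:bip}
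Theorems~\ref{thm:KP} and~\ref{thm:toda} hold for bipartite maps, and so do Equations~\eqref{eq:KP}
and~\eqref{eq:toda}.
\end{proposition}

\begin{proof}
Equation~\eqref{eq:zero} is unchanged. In Lemma~\ref{lem:step}, a merge with an active boundary is the
emission of $k+a_p-1$, which is still the only step of increment $-a_p-k$. In a separating split, the sign
given to the passive piece agrees with its colour when that piece is an isolated vertex. When the active
piece is an isolated vertex, it is marked. Its colour can then be erased, because it is determined by its
side. So Lemma~\ref{lem:step} holds as stated. Proposition~\ref{prop:explo}, Section~\ref{sec:ladder}, and
Lemmas~\ref{lem:slide} and~\ref{lem:square} rely on nothing else.

In Lemma~\ref{lem:passive}, $k-2$ becomes $k-1$, and the increments in $\Omega$ are the new ones. The only
other change concerns splits that detach an unmarked isolated vertex. We erase such vertices and keep their
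weights, the coin and the old sign. This replaces the terms $\cA(\bm,i,j)$ of $\Omega$ having $ij=0$ by
$2(x+y)\cA(\bm,k-1)$ if $k\ge2$, and by $4xy\,\cA(\bm)$ if $k=1$. The new operator $\Omega$ is still the same
for $\cK_2$ and $\cM$, and it still removes an edge. The proof of Theorem~\ref{thm:toda} therefore applies,
with Lemma~\ref{lem:square} used for $k+1$ in place of $k$.
\end{proof}

\subsection{Maps counted by vertices and faces.}

\begin{corollary}[\cite{CC}]
The recurrence~\eqref{eq:CC} holds.
\end{corollary}

\begin{proof}
In the bipartite setting, take $t_2=t$ and all other $t_m$ equal to $0$. Tutte's bijection between maps and
bipartite quadrangulations gives $F_1=\sum_{n\geq0}q_nt^n$. An additional boundary of half-degree $1$ is a
marked edge, and one of half-degree $2$ is a marked white-to-black side of an inner face. Root-edge deletion
gives
\[
F_1=xy+tF_2,\qquad F_{2,1}=tF_{3,1}+(x+y)F_{1,1}+F_2 .
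\]
Therefore
\begin{align*}
F_{1,1}&=\sum_{n\geq0}(2n+1)q_nt^n,&
F_{1,1,1,1}&=\sum_{n\geq0}(2n+3)(2n+2)(2n+1)q_nt^n,\\
F_{2,2}&=\sum_{n\geq2}2(n-1)q_nt^{n-2},&
F_{3,1}&=\sum_{n\geq2}(2n-1)\big(q_n-(x+y)q_{n-1}\big)t^{n-2}.
\end{align*}
For $n\ge2$, the coefficient of $t^{n-2}$ in~\eqref{eq:KP} is twice~\eqref{eq:CC}. The case $n=1$ says that
$q_1=(x+y)xy$, which is clear.
\end{proof}

\subsection{Bipartite maps with prescribed face degrees.}

Let $B_g(\ff)$ be the number of rooted bipartite maps of genus $g$ with $f_i$ faces of degree $2i$. They have
$n=\sum_iif_i$ edges. Set $B_g(\mathbf0)=\mathbf 1_{g=0}$.

\begin{corollary}[\cite{L2}]
We have
\begin{equation}\label{eq:louf}
\binom{n+1}{2}B_g(\ff)=\sum_{\substack{\ff'+\ff''=\ff,\ \ff''\ne\mathbf0\\ g'+g''+\kappa=g}}
(n'+1)\binom{v''}{2\kappa+2}B_{g'}(\ff')B_{g''}(\ff''),
\end{equation}
where $n'=\sum_iif'_i$, and $v''$ is the number of vertices of the maps counted by $B_{g''}(\ff'')$.
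\end{corollary}

\begin{proof}
Set $y=x$, multiply the bipartite form of~\eqref{eq:toda} by $t_m$, and sum over $m$. Collapsing the two digons
shows that $F_{1,1}$ counts rooted bipartite maps with multiplicity $n+1$. The series $\sum_mt_mF_{1,1,m}$ counts
them with multiplicity $n(n+1)$, since the third boundary amounts to a marked white-to-black side of an inner face.
The series $\sum_mt_mF^{\rm ev}_m$ counts rooted bipartite maps with $2\kappa+2$ marked vertices, for all
$\kappa\geq0$. By Euler's formula, the conservation of unmarked vertices is equivalent to $g'+g''+\kappa=g$.
\end{proof}

\end{document}
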